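\documentclass[11pt]{article}
\usepackage[hmargin=3cm,vmargin=1in,a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Om}{\Omega}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\fh}{\mathfrak h}
\newcommand{\dr}{\mathrm d}
\newcommand{\ir}{\mathrm i}
\newcommand{\db}{\overline\partial}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}

\begin{document}
\title{Sharp genus-free bounds for the index and nullity\\of minimal surfaces}
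\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the index and the nullity of a meromorphic function of degree $d$, on a compact Riemann surface of any genus, add up to at most $4d$. This determines the best constant in the eigenvalue count behind Tysk's 1987 index estimate, whose constant was $7.68183$, and removes the genus term from a bound of Ejiri and Micallef. For two-sided minimal surfaces in $\R^3$ the inequality reads $\ind+\nul\leq\frac1\pi\int|K|$, and it also holds for compact surfaces with boundary, whatever their topology. For one-sided, possibly branched, surfaces the best constant is shown to be $\frac3{2\pi}$. The method also gives sharp Berezin--Li--Yau inequalities on projective curves and on minimal surfaces without flux.
\end{abstract}

\section{Introduction and main results}\label{sec:intro}

Let $\Sigma$ be a connected Riemann surface and $\phi:\Sigma\to\Sph$ a nonconstant holomorphic map to the unit sphere. We give $\Sigma$ the pulled-back metric, which has conical singularities at the critical points of $\phi$, and write $\dr m$ for its area element. Throughout, $\Om$ is one of the following:
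\begin{itemize}
\item the whole of $\Sigma$, assumed compact (the \emph{closed case});
\item a relatively compact open set with nonempty smooth boundary (the \emph{Dirichlet case}).
\end{itemize}
We put $|\Om|=m(\Om)$. In the closed case $|\Om|=4\pi d$, where $d$ is the degree of $\phi$. The Laplacian $H$, defined by the Dirichlet integral on $H^1_0(\Om)\subset L^2(\Om,\dr m)$, has a discrete spectrum
\[
0\leq\lambda_1\leq\lambda_2\leq\cdots.
\]
The \emph{index} and the \emph{nullity} of $\phi$ on $\Om$ are
\[
\ind=\#\{i:\lambda_i<2\},\qquad \nul=\#\{i:\lambda_i=2\}.
\]
In the closed case the three components of $\phi$ are eigenfunctions with eigenvalue $2$, so $\nul\geq3$.

The terminology comes from geometry. Let $M$ be a nonflat two-sided minimal surface in $\R^3$ or in a flat three-torus, with Gauss curvature $K$. For a suitable orientation its Gauss map $\phi$ is holomorphic, $\dr m=|K|\,\dr A$, and the second variation of area is
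\begin{equation}\label{eq:Q}
Q[u]=\int_M\left(|\nabla u|^2+2Ku^2\right)\dr A=\int_M|\nabla u|^2\,\dr A-2\int_Mu^2\,\dr m.
\end{equation}
Since the Dirichlet integral is conformally invariant, $\ind$ and $\nul$ are the Morse index and the nullity of $\Om\subset M$. If $M\subset\R^3$ is complete, of finite total curvature, and has at most finitely many branch points, then $\phi$ extends to a compact surface $\Sigma$. The index of the extension is the Morse index of $M$, and its nullity is the dimension of the space of bounded Jacobi fields; see \cite{FC,MR} and \cite[\S3]{EM}.

The first bound for the index in terms of the total curvature is due to Tysk \cite{Ty}, who proved that $\ind\leq7.68183\,d$ in the closed case. His argument compares heat traces and counts the eigenvalue $2$ as well, so what it establishes is
\begin{equation}\label{eq:Tysk}
\ind+\nul\leq c\,d
\end{equation}
with $c=7.68183$, in every genus. Later improvements involve the genus $g$ of $\Sigma$. For $g=0$ one has $\ind\leq2d-1$ \cite{EK,MR}. In general, Nayatani \cite[Theorem~4]{Na} (for $d\geq2$) and Ejiri and Micallef \cite[Theorem~3.2]{EM} obtained, respectively,
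\begin{equation}\label{eq:known}
\ind+\nul\leq3d+3g\qquad\text{and}\qquad\ind+\nul\leq4d+2g.
\end{equation}
The genus is not bounded in terms of $d$, so neither of these implies \eqref{eq:Tysk} with any $c$. For surfaces with boundary, Grigor'yan and Yau \cite{GY} bounded the index by an absolute constant times the total curvature. See \cite[\S7]{HK} and \cite{CM} for more on the relation between index and total curvature.

Our purpose is to find the best constant in \eqref{eq:Tysk}. The identity map of the sphere shows that $c\geq4$. The main result is that $c=4$ is admissible, even in the presence of a boundary.

\begin{theorem}\label{thm:main}
In both the closed and the Dirichlet case,
\begin{equation}\label{eq:main}
\ind+\nul\leq\frac{|\Om|}{\pi}.
\end{equation}
Equality holds if and only if $\Om$ is closed and $d=1$. In particular, the best constant in \eqref{eq:Tysk} is $c=4$, and every meromorphic function of degree $d\geq2$ on a compact Riemann surface satisfies
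\begin{equation}\label{eq:strict}
\ind+\nul\leq4d-1,\qquad\ind\leq4d-4.
\end{equation}
\end{theorem}

The first inequality in \eqref{eq:strict} is stronger than the bound of Ejiri and Micallef for all $g$, and stronger than that of Nayatani as soon as $3g\geq d$.

The proof is based on an idea of Speciel \cite{Sp}, in the form given to it by Levitin, Polterovich and Speciel \cite{LPS} in their work on planar Aharonov--Bohm operators. They let multiplication by the complex coordinate act on the energy space. Its self-commutator is nonnegative, and its trace is controlled by the area, as in the Berger--Shaw theorem \cite{BS}. Sum rules of the kind found in \cite{HS,LP} then turn this into eigenvalue bounds. Nothing in this scheme depends on the topology, which is why it suits our problem. A compact surface has no nonconstant holomorphic functions, so we multiply instead by holomorphic sections of a line bundle. This couples $H$ to a second operator and produces two area bounds in place of one. The constant $4$ comes from using them together.

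We record the consequences for minimal surfaces first.

\begin{corollary}\label{cor:minimal}
Let $M$ be a connected nonflat two-sided minimal surface.
\begin{enumerate}
\item[(i)] If $M$ is complete and of finite total curvature in $\R^3$, or closed in a flat three-torus, with finitely many branch points allowed, then
\[
\ind(M)+\nul(M)\leq\frac1\pi\int_M|K|\,\dr A.
\]
Equality holds exactly when $\int_M|K|\,\dr A=4\pi$, as for the catenoid and Enneper's surface.
\item[(ii)] If $M$ is immersed in $\R^3$, with no assumption on its completeness or its topology, then $\ind(M)\leq\frac1\pi\int_M|K|\,\dr A$.
\end{enumerate}
\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor:minimal}]
For (i), apply Theorem~\ref{thm:main} to the extended Gauss map. In (ii), the index of $M$ is by definition the supremum of the indices of its relatively compact smooth subdomains, and \eqref{eq:main} applies to each of them.
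\end{proof}

Although \eqref{eq:main} is strict for $d\geq2$, it is sharp as an eigenvalue estimate in every degree and every genus.

\begin{corollary}\label{cor:inf}
Let $\Sigma$ be compact and let $\phi$ have degree $d\geq2$. Then $\lambda_{4d}(\phi)>2$, and the infimum of $\lambda_{4d}(\sigma\circ\phi)$ over all M\"obius transformations $\sigma$ equals $2$.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor:inf}]
The lower bound is \eqref{eq:strict}. Given a small closed disc $D\subset\Sph$, choose $\sigma$ so that all critical values of $\sigma\circ\phi$ lie inside $D$. The preimage of $\Sph\setminus D$ then consists of $d$ isometric copies of it. By the min--max principle, $\lambda_{4d}(\sigma\circ\phi)$ is at most the fourth Dirichlet eigenvalue of $\Sph\setminus D$, which tends to $2$ as $D$ shrinks to a point.
\end{proof}

We do not determine the best constant for the index \emph{alone}. Theorem~\ref{thm:main} lowers it from $7.68183$ to $4$, but we do not claim that $\ind\leq4d-4$ is optimal for $d\geq3$. It is optimal for $d=2$.

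\begin{remark}\label{rem:hex}
The following example, for which no novelty is claimed, gives equality in both parts of \eqref{eq:strict}. Let $\Gamma$ be the hexagonal lattice, $\Sigma=\C/\Gamma$, and $\phi$ the quotient map by $x\mapsto-x$, so that $d=2$. Translations by half-periods induce a finite group of M\"obius transformations, and we normalise $\phi$ so that these are rotations. The translations then preserve $\dr m$ and the form $Q$ of $H-2$.

Let $\pm\xi_1,\pm\xi_2,\pm\xi_3$ be the shortest nonzero vectors with $\xi\cdot\Gamma\subset2\pi\Z$. For $n=1,2,3$, the functions $\cos(\xi_n\cdot x)$ and $\sin(\xi_n\cdot x)$ transform by a nontrivial character of the group of half-period translations, and the three characters are distinct. Each cosine descends to a function on $\Sph$ with mean zero, so $Q[\cos(\xi_n\cdot x)]\geq0$. On the other hand,
\[
Q[\cos(\xi_n\cdot x)]+Q[\sin(\xi_n\cdot x)]=\frac{8\pi^2}{\sqrt3}-16\pi<0.
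\]
The constant function and the three sines are therefore $Q$-negative and mutually $Q$-orthogonal. Hence $\ind\geq4$, and \eqref{eq:strict} forces $\ind=4$ and $\nul=3$.
\end{remark}

A one-sided minimal surface is studied through its two-sided double cover; see \cite{Ross,CM}. The cover carries an antiholomorphic involution $\tau$ with $\phi\circ\tau=-\phi$, and normal variations correspond to \emph{odd} functions, those with $u\circ\tau=-u$. We write $\ind^-$ and $\nul^-$ for the index and nullity counted among odd functions. Here too we find the best constant.

\begin{theorem}\label{thm:onesided}
Let $\tau$ be an antiholomorphic involution of $\Sigma$ with $\phi\circ\tau=-\phi$ and $\tau(\Om)=\Om$. Then
\begin{equation}\label{eq:onesided}
\ind^-+\nul^-\leq\frac{3|\Om|}{4\pi}.
\end{equation}
Equality holds if and only if $\Om$ is closed and $d=1$.
\end{theorem}

Passing to the double cover doubles the total curvature. Thus the inequalities of Corollary~\ref{cor:minimal} hold for one-sided surfaces with $\frac3{2\pi}$ in place of $\frac1\pi$, and equality in (i) is attained by Henneberg's branched surface, for which $d=1$. For $d\geq2$ we get $\ind^-\leq3d-4$. The bound given in \cite{CM} for complete one-sided immersions is $6d-6$.

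In Section~\ref{sec:area} we introduce the second operator and prove the sum rules and the two area bounds. Theorems~\ref{thm:main} and~\ref{thm:onesided} are deduced from them in Sections~\ref{sec:two} and~\ref{sec:one}. Section~\ref{sec:further} treats curves in projective space (Theorem~\ref{thm:curves}) and the Laplacian on minimal surfaces without flux (Theorem~\ref{thm:flux}).

\section{The sum rules and two area bounds}\label{sec:area}

With a view to Section~\ref{sec:further}, we allow $\phi$ to be a nonconstant holomorphic map to $\CP^N$. The Fubini--Study metric is normalised so that projective lines are unit spheres; thus $\CP^1=\Sph$. In a local coordinate $w=x_1+\ir x_2$, write $\phi=[f_0:\dots:f_N]$ with $f=(f_0,\dots,f_N)$ holomorphic and nowhere zero. Then
\[
\dr m=4\kappa\,\dr x,\qquad
\kappa=\partial_w\partial_{\bar w}\log|f|^2=\frac{|f|^2|f'|^2-|\langle f',f\rangle|^2}{|f|^4}.
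\]
The function $\kappa$ is smooth and nonnegative, and its zeros are isolated.

Let $L=\phi^*\mathcal O(1)$. This Hermitian line bundle has local holomorphic frames $e$ with $|e|=|f|^{-1}$, and global holomorphic sections $s_\alpha=f_\alpha e$, $0\leq\alpha\leq N$. The metric identifies the conjugate bundle with $L^{-1}$, so $\bar s_\alpha$ is a section of $L^{-1}$. We denote by $\partial$ and $\db$ the covariant derivatives along $\partial_w$ and $\partial_{\bar w}$ for the Chern connections. Since $\partial s_\alpha=(f_\alpha'-f_\alpha\partial_w\log|f|^2)e$, we have
\begin{equation}\label{eq:s}
\begin{gathered}
\db s_\alpha=0,\qquad \partial\bar s_\alpha=0,\qquad \partial\db\bar s_\alpha=-\kappa\bar s_\alpha,\\
\sum_\alpha|s_\alpha|^2=1,\qquad\sum_\alpha\bar s_\alpha\,\partial s_\alpha=0,\qquad\sum_\alpha|\partial s_\alpha|^2=\kappa.
\end{gathered}
\end{equation}
On sections of $L^{-1}$ the curvature identity is $\db\partial-\partial\db=\kappa$.

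From now on, norms and inner products are those of $L^2(\Om,\dr m)$. On the energy spaces $\cE=H^1_0(\Om;\C)$ and $\cE'=H^1_0(\Om;L^{-1})$, consider the forms
\begin{equation}\label{eq:forms}
\begin{split}
\fh[u]&=4\int_\Om|\db u|^2\,\dr x=4\int_\Om|\partial u|^2\,\dr x,\\
\fh'[v]&=4\int_\Om|\db v|^2\,\dr x=4\int_\Om|\partial v|^2\,\dr x+\|v\|^2.
\end{split}
\end{equation}
The integrals do not depend on the coordinate, and the second equality in each line is an integration by parts. The form $\fh$ is the Dirichlet integral. By the Poincar\'e inequality, the form norms are equivalent to the $H^1$ norms of a smooth background metric. Hence both forms are closed, and the associated operators $H\geq0$ and $H'\geq1$ have compact resolvents.

Both operators act as $-\kappa^{-1}\partial\db$. Their eigenvectors solve equations $-\partial\db\psi=\lambda\kappa\psi$ with smooth coefficients, so they are smooth on $\overline\Om$. A smooth $\psi$ vanishing on $\partial\Om$ belongs to the operator domain whenever $\kappa^{-1}\partial\db\psi\in L^2(\dr m)$.

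The counting function of either operator satisfies
\begin{equation}\label{eq:Weyl0}
\limsup_{T\to\infty}\frac{\#\{\text{eigenvalues}\leq T\}}{T}\leq\frac{|\Om|}{4\pi}.
\end{equation}
To see this, replace $\dr m$ in the denominator of the Rayleigh quotient by $\dr m+\varepsilon\,\dr m_0$, where $\dr m_0$ is a smooth positive area element. This can only lower the eigenvalues. The new operators are of Laplace type for a smooth metric, so Weyl's law applies to them, and we let $\varepsilon\to0$.

We need $H$ to be invertible, and therefore work on a pair of subspaces $\cH\subset L^2(\Om;\C)$ and $\cH'\subset L^2(\Om;L^{-1})$, in one of two settings.
\begin{enumerate}
\item[(D)] In the Dirichlet case, $\cH$ and $\cH'$ are the whole spaces, and we put $r=|\Om|/(4\pi)$.
\item[(C)] In the closed case with $N=1$ and $d\geq2$, they are the orthogonal complements of the functions and of the sections pulled back from $\Sph$, and we put $r=d-1$.
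\end{enumerate}
In setting (C), the two spaces of pull-backs are spanned by pull-backs of eigenvectors on $\Sph$, which are eigenvectors on $\Sigma$. Hence $\cH$ and $\cH'$ reduce $H$ and $H'$. Multiplication by $s_\alpha$ and multiplication by $\bar s_\alpha$ take pull-backs to pull-backs and are adjoint to each other, so
\[
s_\alpha\cH'\subset\cH,\qquad\bar s_\alpha\cH\subset\cH'.
\]
Also, by Weyl's law on $\Sph$, the pull-backs account for $(1+o(1))T$ of the eigenvalues up to $T$ of each operator.

In either setting, let $(u_i)$ and $(v_j)$ be orthonormal eigenbases of $H$ in $\cH$ and of $H'$ in $\cH'$. Until the end of Section~\ref{sec:one}, $\lambda_i$ and $\mu_j$ denote the corresponding eigenvalues in nondecreasing order. Then $\lambda_i>0$, $\mu_j\geq1$, and \eqref{eq:Weyl0} gives
\begin{equation}\label{eq:Weyl}
\#\{i:\lambda_i\leq T\}\leq(r+o(1))T,\qquad\#\{j:\mu_j\leq T\}\leq(r+o(1))T.
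\end{equation}
The two spectra are linked by the numbers
\[
p_{ij}=\sum_\alpha|\langle\bar s_\alpha u_i,v_j\rangle|^2=\sum_\alpha|\langle u_i,s_\alpha v_j\rangle|^2.
\]

\begin{lemma}\label{lem:rules}
For every $i$,
\begin{equation}\label{eq:rows}
\sum_jp_{ij}=1,\qquad\sum_jp_{ij}(\mu_j-1-\lambda_i)=0,\qquad\sum_jp_{ij}(\mu_j-1-\lambda_i)^2=\lambda_i,
\end{equation}
and for every $j$,
\begin{equation}\label{eq:columns}
\sum_ip_{ij}=1,\qquad\sum_ip_{ij}(\lambda_i-\mu_j)=0,\qquad\sum_ip_{ij}(\lambda_i-\mu_j)^2=\mu_j.
\end{equation}
\end{lemma}

\begin{proof}
The first identity in each line is Parseval's, since $\sum_\alpha|s_\alpha|^2=1$. The Leibniz rule and \eqref{eq:s} give
\[
(H'-1-\lambda_i)(\bar s_\alpha u_i)=-\kappa^{-1}\,\overline{\partial s_\alpha}\,\partial u_i,
\qquad
(H-\mu_j)(s_\alpha v_j)=-\kappa^{-1}\,\partial s_\alpha\,\db v_j.
\]
Because $\sum_\alpha|\partial s_\alpha|^2=\kappa$, the squared norms of the right-hand sides, summed over $\alpha$, are
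\[
4\int_\Om|\partial u_i|^2\,\dr x=\lambda_i\qquad\text{and}\qquad4\int_\Om|\db v_j|^2\,\dr x=\mu_j.
\]
This shows that $\bar s_\alpha u_i$ and $s_\alpha v_j$ lie in the operator domains, and proves the third identities. For the second ones, pair the two formulae with $\bar s_\alpha u_i$ and $s_\alpha v_j$ respectively, sum over $\alpha$, and use $\sum_\alpha\bar s_\alpha\partial s_\alpha=0$.
\end{proof}

Every series in $i$ or $j$ with weights $p_{ij}$ that appears below has terms of at most quadratic growth in the eigenvalue, so it converges absolutely by Lemma~\ref{lem:rules}.

Now set
\begin{equation}\label{eq:ab}
a_i=1-\lambda_i\sum_j\frac{p_{ij}}{\mu_j},\qquad
b_j=1-(\mu_j-1)\sum_i\frac{p_{ij}}{\lambda_i}.
\end{equation}
These numbers have the following meaning. Let $M_\alpha$ be multiplication by $s_\alpha$, acting from $\cE'\cap\cH'$ to $\cE\cap\cH$, with adjoints taken in the energy inner products. Then $\sum_\alpha M_\alpha^*M_\alpha=I$, so $I-\sum_\alpha M_\alpha M_\alpha^*$ plays the part of the self-commutator in \cite{LPS}. Its diagonal entries are the $a_i$. The $b_j$ arise in the same way from multiplication by $\bar s_\alpha$ and the form $\fh'-\|\cdot\|^2$. The proofs of the next two lemmas adapt the arguments of \cite[\S3]{LPS}.

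\begin{lemma}\label{lem:positive}
We have $a_i\geq0$ and $b_j\geq0$ for all $i$ and $j$.
\end{lemma}

\begin{proof}
Fix $i$, and let $\psi_\alpha=(H')^{-1}(\bar s_\alpha u_i)$ and $\psi=\sum_\alpha s_\alpha\psi_\alpha\in\cE$. Then
\[
q:=\sum_j\frac{p_{ij}}{\mu_j}=\sum_\alpha\fh'[\psi_\alpha]=\langle\psi,u_i\rangle.
\]
Since $\db\psi=\sum_\alpha s_\alpha\db\psi_\alpha$, the Cauchy--Schwarz inequality gives $|\db\psi|^2\leq\sum_\alpha|\db\psi_\alpha|^2$ pointwise. Therefore
\[
\lambda_iq^2=\lambda_i|\langle\psi,u_i\rangle|^2\leq\fh[\psi]\leq\sum_\alpha\fh'[\psi_\alpha]=q,
\]
so $\lambda_iq\leq1$, which is $a_i\geq0$.

Now fix $j$, and let $\chi_\alpha=H^{-1}(s_\alpha v_j)$, the inverse being taken in $\cH$, and $\chi=\sum_\alpha\bar s_\alpha\chi_\alpha\in\cE'$. Then
\[
q':=\sum_i\frac{p_{ij}}{\lambda_i}=\sum_\alpha\fh[\chi_\alpha]=\langle\chi,v_j\rangle.
\]
This time $\partial\chi=\sum_\alpha\bar s_\alpha\partial\chi_\alpha$. Using $H'-1\geq0$ and the second expressions in \eqref{eq:forms}, we get
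\[
(\mu_j-1)(q')^2\leq\fh'[\chi]-\|\chi\|^2=4\int_\Om|\partial\chi|^2\,\dr x\leq\sum_\alpha\fh[\chi_\alpha]=q',
\]
so $b_j\geq0$.
\end{proof}

\begin{lemma}\label{lem:area}
We have
\begin{equation}\label{eq:area}
\sum_ia_i\leq r,\qquad\sum_jb_j\leq r.
\end{equation}
\end{lemma}

\begin{proof}
For $T>0$, $x\geq0$ and $y>0$, let
\[
F(x,y)=\frac{(T-x)(y-T)(y-x)}{y}.
\]
Then $F\geq0$ when $x<T\leq y$, and $F\leq0$ when $y<T\leq x$. It follows that
\begin{equation}\label{eq:cancel}
\sum_{i:\lambda_i<T}\ \sum_jp_{ij}F(\lambda_i,\mu_j)-\sum_{j:\mu_j<T}\ \sum_ip_{ij}F(\lambda_i,\mu_j)\geq0,
\end{equation}
because the terms with $\lambda_i<T$ and $\mu_j<T$ occur in both double sums and cancel.

By \eqref{eq:rows} and \eqref{eq:ab}, $\sum_jp_{ij}(\mu_j-\lambda_i)=1$ and $\sum_jp_{ij}(\mu_j-\lambda_i)/\mu_j=a_i$. Hence
\[
\sum_jp_{ij}F(\lambda_i,\mu_j)=(T-\lambda_i)(1-Ta_i).
\]
Writing $T-\lambda_i=(T-\mu_j)+(\mu_j-\lambda_i)$ and using \eqref{eq:columns}, we find
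\[
\sum_ip_{ij}F(\lambda_i,\mu_j)=\mu_j-T.
\]
Thus \eqref{eq:cancel} becomes
\[
\sum_i\left(1-\frac{\lambda_i}T\right)_+a_i\leq\frac1{T^2}\sum_i(T-\lambda_i)_++\frac1{T^2}\sum_j(T-\mu_j)_+.
\]
By \eqref{eq:Weyl}, each term on the right is at most $r/2+o(1)$ as $T\to\infty$. Since $a_i\geq0$, monotone convergence gives the first bound in \eqref{eq:area}.

For the second bound, we use $F(\mu_j-1,\lambda_i)$ and exchange the roles of $i$ and $j$. The same computations give
\[
\sum_ip_{ij}F(\mu_j-1,\lambda_i)=(T+1-\mu_j)(1-Tb_j),\qquad
\sum_jp_{ij}F(\mu_j-1,\lambda_i)=\lambda_i-T,
\]
by \eqref{eq:columns} and \eqref{eq:rows} respectively. Consequently
\[
\sum_j\left(1-\frac{\mu_j-1}T\right)_+b_j\leq\frac1{T^2}\sum_j(T+1-\mu_j)_++\frac1{T^2}\sum_i(T-\lambda_i)_+,
\]
and we again let $T\to\infty$.
\end{proof}

\section{Proof of the two-sided theorem}\label{sec:two}

We remain in setting (D) or (C). Fix $\Lambda\geq2$; only $\Lambda=2$ is needed before Section~\ref{sec:further}. Put
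\[
I=\{i:\lambda_i\leq\Lambda\},\qquad P_j=\sum_{i\in I}p_{ij}.
\]
We begin with three consequences of the sum rules.

\begin{lemma}\label{lem:moments}
\begin{enumerate}
\item[(i)] Suppose that $\mu_j>\Lambda$, and let $\ell_j=\mu_j(\mu_j-1)/(\mu_j-\Lambda)$. Then $\ell_j>\Lambda$ and
\begin{equation}\label{eq:quadratic}
\sum_{i\notin I}p_{ij}(\lambda_i-\Lambda)(\lambda_i-\ell_j)\leq0.
\end{equation}
\item[(ii)] If $\Lambda=2$, then $P_j<1$ for every $j$.
\item[(iii)] If $\Lambda=2$ and $I\neq\varnothing$, then $\mu_1\leq3$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), clearly $\ell_j>\mu_j>\Lambda$. By \eqref{eq:columns}, the sum in \eqref{eq:quadratic} extended over all $i$ equals
\[
\mu_j+(\mu_j-\Lambda)(\mu_j-\ell_j)=\mu_j(2-\Lambda)\leq0,
\]
and its terms with $i\in I$ are nonnegative.

For (ii), \eqref{eq:columns} gives $\sum_ip_{ij}\lambda_i(\lambda_i-2)=\mu_j(\mu_j-1)\geq0$. If $P_j=1$, then every term is nonpositive, so $\lambda_i=2$ whenever $p_{ij}>0$. The second identity in \eqref{eq:columns} then gives $\mu_j=2$ and the third gives $\mu_j=0$, a contradiction.

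Finally, $\mu_1\leq\sum_jp_{1j}\mu_j=\lambda_1+1$ by \eqref{eq:rows}, which proves (iii).
\end{proof}

\begin{lemma}\label{lem:count}
We have $\#I\leq2\Lambda r$, and the inequality is strict for $\Lambda=2$.
\end{lemma}

\begin{proof}
Consider the function
\[
G(\lambda,\mu)=\frac{\mu-\Lambda}{\mu}\,\lambda-\mu+\frac{\Lambda(\mu-1)}{\lambda}.
\]
By Lemma~\ref{lem:rules} and \eqref{eq:ab},
\begin{align*}
\sum_jp_{ij}G(\lambda_i,\mu_j)&=\lambda_i-\Lambda(1-a_i)-(\lambda_i+1)+\Lambda=\Lambda a_i-1,\\
\sum_ip_{ij}G(\lambda_i,\mu_j)&=(\mu_j-\Lambda)-\mu_j+\Lambda(1-b_j)=-\Lambda b_j.
\end{align*}
The second identity gives two expressions for the same quantity,
\begin{equation}\label{eq:S}
S_j:=\Lambda b_j+\sum_{i\in I}p_{ij}G(\lambda_i,\mu_j)=-\sum_{i\notin I}p_{ij}G(\lambda_i,\mu_j).
\end{equation}
The first identity and Lemmas~\ref{lem:positive} and~\ref{lem:area} give
\begin{equation}\label{eq:sumS}
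\#I+\sum_jS_j=\Lambda\sum_{i\in I}a_i+\Lambda\sum_jb_j\leq2\Lambda r.
\end{equation}
Put $\gamma_j=G(\Lambda,\mu_j)=\Lambda-1-\Lambda^2/\mu_j$. We claim that
\begin{equation}\label{eq:claim}
S_j\geq(-\gamma_j)_+(1-P_j)\qquad\text{for every }j.
\end{equation}

If $\mu_j\leq\Lambda$, then $\gamma_j<0$ and $G(\lambda,\mu_j)$ is nonincreasing in $\lambda$. Thus $G(\lambda_i,\mu_j)\leq\gamma_j$ for $i\notin I$, and \eqref{eq:claim} follows from the second expression in \eqref{eq:S}.

If $\mu_j>\Lambda$, a direct expansion shows that
\begin{equation}\label{eq:Gfactor}
G(\lambda,\mu_j)=\gamma_j+\frac{\mu_j-\Lambda}{\mu_j}\cdot\frac{(\lambda-\Lambda)(\lambda-\ell_j)}{\lambda}.
\end{equation}
When $\gamma_j\geq0$, this is nonnegative for $0<\lambda\leq\Lambda$. Since $b_j\geq0$, the first expression in \eqref{eq:S} gives $S_j\geq0$. When $\gamma_j<0$, we use the inequality
\[
\frac{(\lambda-\Lambda)(\lambda-\ell_j)}{\ell_j}-\frac{(\lambda-\Lambda)(\lambda-\ell_j)}{\lambda}
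=\frac{(\lambda-\Lambda)(\lambda-\ell_j)^2}{\lambda\ell_j}\geq0,\qquad\lambda>\Lambda.
\]
Together with \eqref{eq:Gfactor} and \eqref{eq:quadratic}, it yields $\sum_{i\notin I}p_{ij}G(\lambda_i,\mu_j)\leq\gamma_j(1-P_j)$. This completes the proof of \eqref{eq:claim}.

In particular $S_j\geq0$ for all $j$, and \eqref{eq:sumS} gives $\#I\leq2\Lambda r$. Let $\Lambda=2$. If $I$ is empty, the inequality is strict because $r>0$. Otherwise $\gamma_1=1-4/\mu_1<0$ and $P_1<1$ by Lemma~\ref{lem:moments}, so $S_1>0$ and the inequality is again strict.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\Lambda=2$. In the Dirichlet case, Lemma~\ref{lem:count} gives $\ind+\nul<4r=|\Om|/\pi$.

In the closed case, the functions pulled back from $\Sph$ contribute exactly four eigenvalues in $[0,2]$, namely $0,2,2,2$. If $d=1$ there are no others, and \eqref{eq:main} is an equality. If $d\geq2$, Lemma~\ref{lem:count} in setting (C) shows that there are fewer than $4(d-1)$ others. Hence $\ind+\nul\leq4d-1$, and $\nul\geq3$ gives $\ind\leq4d-4$.
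\end{proof}

\section{Proof of the one-sided theorem}\label{sec:one}

Let $N=1$ and $\Lambda=2$, and let $\tau$ be as in Theorem~\ref{thm:onesided}. It is an isometry, and composition with it preserves the functions pulled back from $\Sph$. In both settings we may therefore choose each $u_i$ to be even or odd. Let $I^-$ be the set of $i\in I$ for which $u_i$ is odd, and put $P_j^-=\sum_{i\in I^-}p_{ij}$. The involution enters only through the following observation.

\begin{lemma}\label{lem:half}
We have $P_j^-\leq\frac12$ for every $j$.
\end{lemma}

\begin{proof}
The value of the $\C^2$-valued function $V=(s_0v_j,s_1v_j)$ at a point $x$ lies in the complex line $\phi(x)\in\CP^1$. Antipodal points of $\Sph=\CP^1$ represent orthogonal lines, so $V$ and $V\circ\tau$ are pointwise orthogonal. Both have norm one. Hence the odd part $(V-V\circ\tau)/2$ has squared norm $\frac12$. This squared norm is the sum of the $p_{ij}$ over all $i$ for which $u_i$ is odd.
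\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:onesided}]
It suffices to prove that $\#I^-<3r$ in settings (D) and (C). In the Dirichlet case this is the strict form of \eqref{eq:onesided}. In the closed case, the odd pull-backs contribute exactly three eigenvalues in $[0,2]$, so the total is $3$ for $d=1$ and less than $3+3(d-1)$ for $d\geq2$. We may assume that $I\neq\varnothing$.

We replace $G$ by
\begin{equation}\label{eq:E1}
E(\lambda,\mu)=2\left(1-\frac\lambda\mu\right)+(\mu-1-\lambda)\left(\frac1\lambda-\frac12\right).
\end{equation}
With $\eta_j=4/\mu_j-1$, this can also be written as
\begin{equation}\label{eq:E2}
E(\lambda,\mu_j)=1-\eta_j-\frac{\lambda-2}2\left(\eta_j+\frac{\mu_j-1}\lambda\right).
\end{equation}
From \eqref{eq:E1} and \eqref{eq:rows}, and from \eqref{eq:E2} and \eqref{eq:columns}, we obtain
\[
\sum_jp_{ij}E(\lambda_i,\mu_j)=2a_i,\qquad
\sum_ip_{ij}E(\lambda_i,\mu_j)=2-\frac{\eta_j\mu_j}2-\frac{\mu_j-1}2-b_j=\frac12-b_j.
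\]
Thus the numbers
\begin{equation}\label{eq:R}
R_j:=b_j+\sum_{i\in I}p_{ij}E(\lambda_i,\mu_j)=\frac12-\sum_{i\notin I}p_{ij}E(\lambda_i,\mu_j)
\end{equation}
satisfy
\[
\sum_jR_j=\sum_jb_j+2\sum_{i\in I}a_i\leq3r.
\]
We have $\sum_jP_j^-=\#I^-$, and $\mu_1\leq3$ by Lemma~\ref{lem:moments}(iii). It is therefore enough to show that $R_j\geq P_j^-$ for every $j$, with strict inequality when $\mu_j<4$. We distinguish three cases.

If $\mu_j\geq4$, then \eqref{eq:E1} shows that $E(\lambda,\mu_j)\geq1$ for $0<\lambda\leq2$. Since $b_j\geq0$, we get $R_j\geq P_j\geq P_j^-$.

If $\mu_j\leq2$, then $\eta_j\geq1$, and \eqref{eq:E2} shows that $E(\lambda,\mu_j)<0$ for $\lambda>2$. Since $P_j<1$, the second expression in \eqref{eq:R} gives $R_j>\frac12\geq P_j^-$.

Finally, let $2<\mu_j<4$, so that $0<\eta_j<1$. We have
\begin{equation}\label{eq:two}
\frac1{\lambda_i}\geq\frac1{\ell_j}-\frac{\lambda_i-\ell_j}{\ell_j^2},
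\qquad
\sum_{i\notin I}p_{ij}(\lambda_i-2)\geq\mu_j-2,
\end{equation}
by convexity and by \eqref{eq:columns}. Also $\eta_j+(\mu_j-1)/\ell_j=2/\mu_j$. Using these facts and \eqref{eq:quadratic}, we find
\begin{align*}
\sum_{i\notin I}p_{ij}(\lambda_i-2)\left(\eta_j+\frac{\mu_j-1}{\lambda_i}\right)
&\geq\frac2{\mu_j}\sum_{i\notin I}p_{ij}(\lambda_i-2)-\frac{\mu_j-1}{\ell_j^2}\sum_{i\notin I}p_{ij}(\lambda_i-2)(\lambda_i-\ell_j)\\
&\geq\frac{2(\mu_j-2)}{\mu_j}=1-\eta_j.
\end{align*}
By \eqref{eq:E2}, \eqref{eq:R} and Lemma~\ref{lem:half}, it follows that
\[
R_j\geq\frac12-(1-\eta_j)(1-P_j)+\frac{1-\eta_j}2=(1-\eta_j)P_j+\frac{\eta_j}2\geq P_j^-.
\]
Suppose that $R_j=P_j^-$. Equality in the last step forces $P_j=\frac12$. Equality in the steps that used \eqref{eq:two} forces $\lambda_i\in\{2,\ell_j\}$ whenever $p_{ij}>0$. Then \eqref{eq:columns} gives $\mu_j=(2+\ell_j)/2$, which by the definition of $\ell_j$ means that $\mu_j=4$. This is a contradiction, so $R_j>P_j^-$.
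\end{proof}

\section{Further extensions}\label{sec:further}

Sections~\ref{sec:area} and~\ref{sec:two} apply to holomorphic curves in any projective space. Lower bounds for the eigenvalues of projective varieties in terms of the degree go back to Gromov \cite{Gr} and to the heat kernel comparison of Li and Tian \cite{LT}. For curves we obtain sharp constants. For domains in $\Sph$ itself, part (ii) below is known; see \cite{St,IL}. Here $\lambda_i$ again denotes the full sequence of eigenvalues of $H$.

\begin{theorem}\label{thm:curves}
Let $\phi:\Sigma\to\CP^N$ be a nonconstant holomorphic map, and give $\Sigma$ the induced metric, normalised as in Section~\ref{sec:area}. The following hold in both the closed and the Dirichlet case.
\begin{enumerate}
\item[(i)] For every $\Lambda\geq2$,
\[
\#\{i:\lambda_i\leq\Lambda\}\leq\frac{\Lambda|\Om|}{2\pi}.
\]
In particular, a projective curve of degree $d$ has at most $4d$ eigenvalues in $[0,2]$.
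\item[(ii)] For every $k\geq1$,
\begin{equation}\label{eq:BLY}
\sum_{i=1}^k\lambda_i\geq\frac{2\pi k^2}{|\Om|}-\frac k2.
\end{equation}
\end{enumerate}
For a projective line, equality holds in (i) when $\Lambda=2$, and in (ii) whenever $k$ is a square.
\end{theorem}

\begin{proof}
Consider first the Dirichlet case. Part (i) is Lemma~\ref{lem:count}. For (ii), put
\[
\nu_j=\sum_{i\leq k}p_{ij}(\mu_j-\lambda_i)=\sum_{i>k}p_{ij}(\lambda_i-\mu_j),
\]
where the two sums agree by \eqref{eq:columns}. The first is nonnegative if $\mu_j\geq\lambda_k$, and the second is nonnegative otherwise. By \eqref{eq:rows} and Lemmas~\ref{lem:positive} and~\ref{lem:area},
\[
\sum_j\nu_j=k,\qquad\sum_j\mu_j\nu_j=\sum_{i\leq k}(2\lambda_i+1),\qquad\sum_j\frac{\nu_j}{\mu_j}=\sum_{i\leq k}a_i\leq\frac{|\Om|}{4\pi}.
\]
The Cauchy--Schwarz inequality now gives $k^2\leq\frac{|\Om|}{4\pi}\sum_{i\leq k}(2\lambda_i+1)$, which is \eqref{eq:BLY}.

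In the closed case, remove a small disc from $\Sigma$. A point has zero capacity, so each Dirichlet eigenvalue of the complement tends to the corresponding eigenvalue of $\Sigma$ as the disc shrinks. This gives (ii) at once. For (i), apply the Dirichlet case with $\Lambda+\varepsilon$, shrink the disc, and let $\varepsilon\to0$.

The statements about equality follow from the spectrum of $\Sph$, which consists of the numbers $l(l+1)$, $l\geq0$, with multiplicities $2l+1$.
\end{proof}

Cheng and Yang \cite{CY} proposed a version of P\'olya's conjecture for Riemannian manifolds. For minimal submanifolds of Euclidean space, its averaged form predicts the Berezin--Li--Yau inequality with the Euclidean constant. Rescaling \eqref{eq:BLY} proves this for a class of minimal surfaces. A conformal minimal immersion $X:\Sigma\to\R^n$ is \emph{without flux} if it has a single-valued harmonic conjugate $X^*$. This holds for simply connected surfaces, and for complex curves in $\C^N$ of any topology. Our argument does not cover surfaces with flux.

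\begin{theorem}\label{thm:flux}
Let $X:\Sigma\to\R^n$ be a conformal minimal immersion without flux, and let $\Om\subset\Sigma$ be a nonempty relatively compact open set with smooth boundary. Denote by $A$ its area and by $\lambda_i^X$ its Dirichlet eigenvalues in the metric induced by $X$. Then
\[
\sum_{i=1}^k\lambda_i^X\geq\frac{2\pi k^2}{A},\qquad k\geq1,
\]
and $2\pi$ cannot be replaced by a larger constant.
\end{theorem}

\begin{proof}
The holomorphic map $Z=(X+\ir X^*)/\sqrt2:\Sigma\to\C^n$ induces the same metric as $X$. The metric induced by $\phi_\varepsilon=[1:\varepsilon Z]:\Sigma\to\CP^n$ is $4\varepsilon^2(1+O(\varepsilon^2))$ times this one, uniformly on $\overline\Om$. Apply \eqref{eq:BLY} to $\phi_\varepsilon$ and multiply by $4\varepsilon^2$. By the min--max principle,
\[
\left(1+O(\varepsilon^2)\right)\sum_{i=1}^k\lambda_i^X\geq\left(1+O(\varepsilon^2)\right)\frac{2\pi k^2}A-2\varepsilon^2k.
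\]
Letting $\varepsilon\to0$ proves the inequality. By Weyl's law, the ratio of its two sides tends to one as $k\to\infty$.
\end{proof}

\subsection*{AI usage statement}

The arguments and the text of this paper were produced by an AI system. They have not been independently refereed.

\end{document}
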